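\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}
\title{\large\bf Sharp differential Harnack inequalities and $W$-entropy for the Witten Laplacian under a negative curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{minipage}{115mm}
{\bf Abstract}.
For positive solutions $u$ of the heat equation on a complete manifold with the $CD(-K,m)$-condition, $K>0$, we prove a differential Harnack inequality in which equality holds exactly for the heat kernel of hyperbolic space. We deduce the optimal lower bound for $\partial_t\log u$ at every time and, with $\rho^2=(m-1)K/4$, the estimate
\[
|\nabla\log u|\le\rho+\sqrt{\partial_t\log u+\rho^2+\max\{m,3\}/(2t)},
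\]
whose constants are optimal. We also obtain a monotone $W$-entropy which is constant only on hyperbolic space. Our exact inequality involves time derivatives of all orders. We show in dimension three that no inequality between $|\nabla\log u|$ and $\partial_t\log u$ alone can be exact, which answers a question of Yu and Zhao in the negative.
\end{minipage}

\section{Introduction}

A differential Harnack inequality bounds the gradient of a positive solution of a parabolic equation by its time derivative. Let $u>0$ solve $\partial_tu=\Delta u$ on a complete $n$-dimensional manifold. If $Ric\ge0$, the inequality of Li and Yau \cite{LY} reads
\begin{equation}\label{LY}
\frac{|\nabla u|^2}{u^2}-\frac{\partial_tu}{u}\le\frac n{2t},
\end{equation}
and it is an identity for the Euclidean heat kernel. If $Ric\ge-K$ with $K>0$, their estimate, as refined by Davies \cite{Da}, is
\begin{equation}\label{Davies}
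\frac{|\nabla u|^2}{u^2}-\alpha\frac{\partial_tu}{u}\le\frac{n\alpha^2}{2t}+\frac{nK\alpha^2}{4(\alpha-1)},\qquad\alpha>1.
\end{equation}
Hamilton \cite{H} and Bakry and Qian \cite{BQ} obtained, respectively,
\begin{align}
\frac{|\nabla u|^2}{u^2}-e^{2Kt}\frac{\partial_tu}{u}&\le\frac n{2t}e^{4Kt},\label{Ham}\\
\frac{|\nabla u|^2}{u^2}-\Big(1+\frac{2Kt}3\Big)\frac{\partial_tu}{u}&\le\frac n{2t}+\frac{nK}2\Big(1+\frac{Kt}3\Big).\label{BQ}
\end{align}
These estimates, and those of Li and Xu \cite{LX}, follow from the inequality of Bakry, Bolley and Gentil \cite{BBG}:
\begin{equation}\label{BBG}
\frac{|\nabla u|^2}{u^2}<\frac{nK}4\Big(1+X+2\sqrt X\coth(Kt\sqrt X)\Big),\qquad X=1+\frac4{nK}\frac{\partial_tu}u>-\frac{\pi^2}{K^2t^2}.
\end{equation}
To our knowledge this is the best estimate available on general complete manifolds. It is never an equality. As $t\to\infty$ it bounds $-\partial_t\log u$ by $nK/4$, whereas the hyperbolic value is $(n-1)K/4$. On closed manifolds one can take $\alpha=1$, with constants depending on the diameter \cite{Z,SWZ}. The problem of finding a sharp form of (\ref{LY}) for $K>0$ is posed in \cite[Problem 10.5]{CLN}; see \cite{GP} for a recent account.

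In constant curvature more is known, because the heat kernel is explicit. Yu and Zhao \cite{YZ1,YZ2} proved that on the hyperbolic space $\Hy^n$ of odd dimension
\begin{equation}\label{YZ}
|\nabla\log u|\le\frac{n-1}2+\sqrt E,\qquad E=\partial_t\log u+\frac{(n-1)^2}4+\frac n{2t},
\end{equation}
and that the same holds in even dimension with $\frac{n+1}{2t}$ in place of $\frac n{2t}$. On $\Hy^3$ they found the inequality
\begin{equation}\label{YZ3}
|\nabla\log u|\le\sqrt E+\ell(2t\sqrt E),\qquad\ell(r)=\coth r-\frac1r,
\end{equation}
which is an identity for the heat kernel. They asked in \cite{YZ1} whether every estimate $\beta|\nabla\log u|^2-\partial_t\log u\le\gamma$, $\beta\ge0$, valid on $\Hy^n$ at time $t$, is valid on all complete manifolds with $Ric\ge-(n-1)$.

We now fix notation. Let $(M,g)$ be a complete connected Riemannian manifold of dimension $n$, let $\phi\in C^\infty(M)$, and put $d\mu=e^{-\phi}dv$. The Witten Laplacian and its $m$-dimensional Bakry-Emery Ricci curvature are
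\[
L=\Delta-\nabla\phi\cdot\nabla,\qquad Ric_{m,n}(L)=Ric(L)-\frac{\nabla\phi\otimes\nabla\phi}{m-n},
\]
where $Ric(L)=Ric+\nabla^2\phi$ and $n\le m<\infty$. If $m=n$, then $\phi$ is constant and terms with denominator $m-n$ are omitted. The $CD(-K,m)$-condition means $Ric_{m,n}(L)\ge-Kg$. We study the heat equation
\begin{equation}\label{heat}
\partial_tu=Lu\quad\text{on }M\times(0,T),
\end{equation}
and write $P_t$ and $p_t(x,y)$ for its semigroup and kernel.

Under $CD(-K,m)$, X.-D. Li \cite{Li05} extended the Li-Yau estimate to (\ref{heat}), and S. Li and X.-D. Li \cite[Theorem 2.1]{LL} extended (\ref{Ham}), with $m$ in place of $n$. Inequality (\ref{BBG}) is also proved in this generality. Harnack inequalities are closely related to Perelman's $W$-entropy \cite{P}. The integral of the Harnack quantity in (\ref{LY}) leads to the entropies of Ni \cite{Ni} and X.-D. Li \cite{Li12}, and (\ref{Ham}) leads to the entropy of \cite{LL}. The latter is not constant on hyperbolic space.

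This paper has three aims. The first is to prove, under $CD(-K,m)$, a Harnack inequality and an entropy monotonicity that are exact on hyperbolic space. The second is to deduce estimates of the classical form with optimal constants; in particular, (\ref{YZ}) holds whenever $Ric\ge-(n-1)$ and $n\ge3$. The third is to answer the question of Yu and Zhao: the answer is yes for $\beta=0$, and no in general.

\section{Statement of main results}

Throughout, we assume the $CD(-K,m)$-condition with $K>0$ and $m>1$. Set
\[
\kappa=\sqrt{\frac K{m-1}},\qquad\rho=\frac{\sqrt{(m-1)K}}2,\qquad c=\frac{\max\{m,3\}}2.
\]
We call $M$ the \emph{model space} if $m=n$ and $M$ is the hyperbolic space of curvature $-\kappa^2$. For a solution $u$ of (\ref{heat}) define
\begin{equation}\label{S}
S(x,a,t)=\frac{\sinh(a\sqrt{L+\rho^2})}{\sqrt{L+\rho^2}}\,u=\sum_{j\ge0}\frac{a^{2j+1}}{(2j+1)!}(\partial_t+\rho^2)^ju(x,t),
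\end{equation}
\[
A=e^{\kappa^2t}(\partial_aS+\rho S)\big|_{a=2\kappa t},\qquad B=e^{\kappa^2t}S\big|_{a=2\kappa t}.
\]
We begin with the exact counterpart of (\ref{LY}).

\begin{theorem}\label{exact}
Let $u$ be a positive solution of $(\ref{heat})$. The series $(\ref{S})$ converges locally uniformly with all derivatives, and
\begin{equation}\label{main}
A\ge\sqrt{u^2+|\nabla B|^2}.
\end{equation}
Equality holds at some point if and only if $M$ is the model space and $u$ is a multiple of a heat kernel $p_t(\cdot,o)$. In that case it holds everywhere, and $A=u\cosh\kappa d(o,\cdot)$.
\end{theorem}

To see the relation with (\ref{LY}), put $U=\sqrt{A^2-|\nabla B|^2}$, so that $U\ge u$. Expanding in $\kappa$ gives
\begin{equation}\label{flat}
\frac{u-U}{2\kappa^2t^2u}=\frac{|\nabla u|^2}{u^2}-\frac{\partial_tu}u-\frac m{2t}+O(\kappa^2).
\end{equation}

The next theorem is a parabolic analogue of the Bishop-Gromov theorem. Let
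\[
h(t)=\int_0^\infty e^{-t(\kappa^2\lambda^2+\rho^2)}\omega(\lambda)\,d\lambda,\qquad\omega(\lambda)=\left|\frac{\Gamma(\frac{m-1}2+i\lambda)}{\Gamma(i\lambda)}\right|^2.
\]
By the Plancherel formula, $p_t(o,o)$ is a constant multiple of $h(t)$ on the model space.

\begin{theorem}\label{mono}
For every positive solution of $(\ref{heat})$, the ratio $u(x,t)/h(t)$ is nondecreasing in $t$. More precisely,
\begin{equation}\label{time}
\frac{\partial_tu}u\ge\frac{h'}h\ge-\rho^2-\frac ct.
\end{equation}
The first inequality is an equality at $(x,t)$ if and only if $M$ is the model space and $u$ is a multiple of the heat kernel with pole $x$.
\end{theorem}

From these two theorems we derive an estimate of the classical form.

\begin{theorem}\label{grad}
Every positive solution of $(\ref{heat})$ satisfies
\begin{equation}\label{C}
\Big(\frac{|\nabla u|}u-\rho\Big)_+^2\le\frac{\partial_tu}u+\rho^2+\frac ct.
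\end{equation}
Equivalently, for every $\alpha>1$,
\begin{equation}\label{Clin}
\frac{|\nabla u|^2}{u^2}-\alpha\frac{\partial_tu}u\le\frac{\max\{m,3\}\,\alpha}{2t}+\frac{(m-1)K\alpha^2}{4(\alpha-1)}.
\end{equation}
For $m=n\ge2$ the constants are optimal: $c$ cannot be lowered in $(\ref{C})$, and for no $\alpha$ can the last term of $(\ref{Clin})$ be lowered.
\end{theorem}

Integration gives a parabolic Harnack inequality.

\begin{theorem}\label{harn}
For every positive solution of $(\ref{heat})$, all $x,y\in M$ and $0<s<t<T$,
\[
\frac{u(x,s)}{u(y,t)}\le\Big(\frac ts\Big)^{c}\exp\frac{\big(d(x,y)+2\rho(t-s)\big)^2}{4(t-s)}.
\]
\end{theorem}

We now apply the construction of \cite{Ni,Li12,LL} to the Harnack quantity (\ref{flat}). No bounded geometry assumption is needed.

\begin{theorem}\label{W}
Let $u=p_t(\cdot,o)$. Then $\mathcal E(t)=\int_M(U-u)\,d\mu$ is finite, nonnegative and nondecreasing. Let $H$ be a primitive of $-\mathcal E/(2\kappa^2t^2)$ and put
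\[
W=H-\frac{\mathcal E}{2\kappa^2t},
\]
so that $W=\frac d{dt}(tH)$ almost everywhere. Then $W$ is constant if $M$ is the model space, and strictly decreasing otherwise.
\end{theorem}

The last result explains why (\ref{main}) contains higher derivatives.

\begin{theorem}\label{counter}
There are a complete smooth three-manifold of sectional curvature at least $-1$ and a positive solution of $\partial_tu=\Delta u$ on it for which $(\ref{YZ3})$ fails at some point.
\end{theorem}

By \cite[Theorem 3.1]{YZ2}, (\ref{YZ3}) is the envelope of linear estimates valid on $\Hy^3$. One of these therefore fails too, which answers the question of Yu and Zhao. We do not determine the smallest possible right-hand side of (\ref{Clin}) for each fixed pair $(\alpha,t)$; Theorem \ref{counter} shows that it is not always the hyperbolic one.

Section 3 contains the proofs of Theorems \ref{exact}--\ref{harn}, and Section 4 that of Theorem \ref{W}. In Section 5 we prove Theorem \ref{counter} and compare our estimates with (\ref{Ham}) and (\ref{BBG}).

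\section{Sharp Harnack inequalities for the Witten Laplacian}

\subsection{Preliminaries}

In Sections 3 and 4 we rescale so that $\kappa=1$. Then $K=m-1=2\rho$ and $c=\max\{\rho,1\}+\frac12$. We use the Bochner formula
\[
\tfrac12L|\nabla v|^2=\langle\nabla v,\nabla Lv\rangle+|\nabla^2v|^2+Ric(L)(\nabla v,\nabla v)
\]
and the following standard consequences of completeness and $CD(-K,m)$; see \cite{BGL,Gr,Q}.

\begin{itemize}
\item[(F1)] $L$ is essentially self-adjoint, $P_t1=1$, and bounded solutions are determined by their initial data. For $v\in C_0^\infty(M)$ we have $|\nabla P_tv|\le e^{Kt}P_t|\nabla v|$, and $P_tv\to0$ at infinity, uniformly for bounded $t$.
\item[(F2)] A smooth nonnegative supersolution $v$ of (\ref{heat}) satisfies $v(\cdot,s+t)\ge P_tv(\cdot,s)$, with equality if $v$ is a solution.
\end{itemize}
The equality in (F2) holds because a positive solution grows at most like $e^{Cd^2}$ on compact time intervals \cite[Theorem 2.2]{LL}, and so lies in the uniqueness class of \cite[Theorem 11.9]{Gr}.

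Call a solution \emph{elementary} if it equals $P_tu_0$ with $0\le u_0\in C_0^\infty(M)$, $u_0\not\equiv0$. By (F2) and interior regularity, every positive solution is a $C^\infty_{loc}$ limit of elementary ones.

The first lemma is the basic computation. It is a Kato inequality for the section $(A,\nabla B)$ of $\mathbb R\oplus TM$, with the Lorentzian connection that is flat on hyperbolic space (compare \cite{MO}). It does not use the relation $K=m-1$.

\begin{lemma}\label{kato}
Let $A,B$ be smooth solutions of
\begin{equation}\label{system}
(\partial_t-L)A=2LB+mA,\qquad(\partial_t-L)B=2A+(1-K)B.
\end{equation}
For smooth $v>0$ put $N=\sqrt{v^2+|\nabla B|^2}$, $G=A-N$ and $\mathcal T=\nabla^2B+Ng$. Then
\begin{equation}\label{id}
N(\partial_t-L-m)G+2\langle\nabla B,\nabla G\rangle+v(\partial_t-L)v=\mathcal R\ge0,
\end{equation}
where
\begin{align*}
\mathcal R={}&|\nabla v|^2+|\mathcal T|^2-\frac{|v\nabla v+\mathcal T\nabla B|^2}{N^2}\\
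&+(Ric_{m,n}(L)+Kg)(\nabla B,\nabla B)+\frac{(\nabla\phi\cdot\nabla B-(m-n)N)^2}{m-n}.
\end{align*}
If $\mathcal R\equiv0$ at some time, then $m=n$, $M=\Hy^n$, and at that time $N=Fv$ and $\nabla B=-v\nabla F$, where $F=\cosh d(o,\cdot)$ for some $o\in M$.
\end{lemma}
{\it Proof}. The Bochner formula and the second equation in (\ref{system}) give
\begin{align*}
N(L-\partial_t)N+|\nabla N|^2={}&|\nabla v|^2-v(\partial_t-L)v+|\nabla^2B|^2\\
&+(Ric(L)+Kg)(\nabla B,\nabla B)-|\nabla B|^2-2\langle\nabla A,\nabla B\rangle.
\end{align*}
Add $N(\partial_t-L)A=2NLB+mN^2+mNG$ and write $\nabla A=\nabla G+\nabla N$. The identity (\ref{id}) then follows from $N(\nabla N+\nabla B)=v\nabla v+\mathcal T\nabla B$ and
\[
|\nabla^2B|^2+2NLB+mN^2+\frac{(\nabla\phi\cdot\nabla B)^2}{m-n}=|\mathcal T|^2+\frac{(\nabla\phi\cdot\nabla B-(m-n)N)^2}{m-n}.
\]
The first line of $\mathcal R$ is nonnegative by the Cauchy-Schwarz inequality for the vectors $(\nabla_ev,\mathcal Te)$ and $(v,\nabla B)$, summed over an orthonormal basis $\{e\}$.

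If $\mathcal R\equiv0$, these vectors are parallel. Hence $X=\nabla B/v$ and $F=N/v=\sqrt{1+|X|^2}$ satisfy $\nabla X=-Fg$. It follows that $\nabla F=-X$, $\nabla^2F=Fg$ and $|\nabla F|^2=F^2-1$. Along a unit speed geodesic starting in the direction $-\nabla F$ we have $F=\cosh(s_0-s)$, so $F(o)=1$ at some point $o$. Then $F=\cosh r$ along every geodesic from $o$, and $\nabla^2F=Fg$ gives $g=dr^2+\sinh^2r\,g_{S^{n-1}}$. Since $\nabla B(o)=0$, the last term of $\mathcal R$ forces $m=n$. \eop

The second lemma concerns the function
\[
V^0(a,t)=\int_0^\infty e^{-t\lambda^2}\Big(\cos a\lambda+\rho\frac{\sin a\lambda}\lambda\Big)\omega(\lambda)\,d\lambda.
\]
It solves $V^0_t=V^0_{aa}$, with $V^0=e^{\rho^2t}h$ and $V^0_a=\rho V^0$ at $a=0$.

\begin{lemma}\label{model}
$(a)$ $-h'/h\le\rho^2+c/t$.

$(b)$ As $t\to0$, we have $V^0\to\infty$ and $tV_a^0/V^0\to0$, uniformly for $0\le a\le2t$.

$(c)$ $Q(\xi,t)=e^{t\xi^2/4}V^0(t\xi,t)$ satisfies $Q(2-\xi,t)=Q(\xi,t)>0$ for $0\le\xi\le2$.
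\end{lemma}
{\it Proof}. (a) Since $2t\int\lambda^2e^{-t\lambda^2}\omega=\int e^{-t\lambda^2}(\omega+\lambda\omega')$, it suffices to show that $\lambda\omega'/\omega\le2\max\{\rho,1\}$. This quotient equals $2$ for $\rho=1$. By the product formula for $\Gamma$, its derivative in $\rho$ is $\sum_{s=\rho,\rho+1,\dots}4\lambda^2s/(s^2+\lambda^2)^2>0$. For $\rho\ge1$ the sum is at most $2$, by the telescoping bound (as in \cite{Ma})
\[
\frac{2s}{(s^2+\lambda^2)^2}\le\frac1{s(s-1)+\lambda^2}-\frac1{s(s+1)+\lambda^2}.
\]

(b) We have $V^0(0,t)\to\infty$ because $\omega\sim\lambda^{2\rho}$ at infinity. By (a), $|V^0(a,t)/V^0(0,t)-1|\le a^2c/(2t)+\rho a$ and $|V^0_a(a,t)|\le(ac/t+\rho)V^0(0,t)$.

(c) We can write
\[
Q(\xi,t)=\frac1{2i}\int_{i\mathbb R}e^{t(z+\xi/2)^2}\,\frac{\Gamma(\rho+1+z)\Gamma(\rho-z)}{\Gamma(1+z)\Gamma(-z)}\,dz.
\]
The quotient is holomorphic and of polynomial growth in $-1\le{\rm Re}\,z\le0$, and is invariant under $z\mapsto-1-z$. This substitution and a shift of the contour give the symmetry. Now $t^2Q_t=Q_{\xi\xi}-\frac t2Q$, with $Q_\xi=\rho tQ$ at $\xi=0$ and hence $Q_\xi=-\rho tQ$ at $\xi=2$. By (b), $Q>0$ for small $t$. The strong maximum principle and Hopf's lemma exclude a first zero. \eop

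\subsection{Proof of Theorem \ref{exact} and Theorem \ref{mono}}

Since $S_t=LS$ and $S_{aa}=(L+\rho^2)S$, differentiation shows that the functions $A,B$ of Section 2 satisfy (\ref{system}) whenever (\ref{S}) converges in $C^\infty_{loc}$.

\medskip\noindent{\it Step 1: $(\ref{main})$ for elementary solutions.} By the spectral theorem, (\ref{S}) converges in the domain of every power of $L$ for $t>0$, and
\[
S=\frac{\sin(a\sqrt{-L-\rho^2})}{\sqrt{-L-\rho^2}}P_tu_0.
\]
As $u_0$ lies in all these domains, $S$ is smooth up to $t=0$, and $A$, $\nabla B$ are continuous in $L^2(\mu)$ with initial values $u_0$, $0$. Apply Lemma \ref{kato} with $v=u$. Since $|\nabla B|\le N$,
\[
(\partial_t-L)G\ge mG-2|\nabla G|,\qquad G(\cdot,0)=0.
\]
Multiplying by $-\eta^2G_-$, where $\eta$ is a cutoff function and $G_-=\max\{-G,0\}$, we get
\[
\frac12\frac d{dt}\int_M\eta^2G_-^2\,d\mu\le\int_M\big((m+2)\eta^2+2|\nabla\eta|^2\big)G_-^2\,d\mu.
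\]
By completeness we may let $\eta\uparrow1$ with $\|\nabla\eta\|_\infty\to0$. Gronwall's lemma gives $G_-=0$.

\medskip\noindent{\it Step 2: proof of $(\ref{time})$.} Let $u$ be elementary, fix $x$, and put $V(a,t)=e^{\rho^2t}(S_a+\rho S)(x,a,t)$. Then $V_t=V_{aa}$, and $V_a=\rho V$ at $a=0$. On $0\le\xi\le2$ the quotient $Z(\xi,t)=(V/V^0)(t\xi,t)$ satisfies
\[
t^2Z_t=Z_{\xi\xi}+bZ_\xi,\qquad b=2Q_\xi/Q,\qquad Z_\xi(0,t)=0.
\]
By Lemma \ref{model}, $b(2-\xi,t)=-b(\xi,t)$, both $Z$ and $Z_\xi$ tend to $0$ uniformly as $t\to0$, and
\[
Z(0,t)=u(x,t)/h(t),\qquad Z(2,t)=A(x,t)/h(t).
\]
We use a reflection argument. On $[0,1]$ the function $Y(\xi,t)=Z(2-\xi,t)-Z(\xi,t)$ solves the same equation as $Z$. It vanishes at $\xi=1$, and it is nonnegative at $\xi=0$ by Step 1. So $Y\ge0$, and therefore $Z_\xi(1,t)\ge0$.

Next, $J=Z_\xi$ solves $t^2J_t=(J_\xi+bJ)_\xi$ and is nonnegative at $\xi=0$ and $\xi=1$. By Kato's inequality $\int_0^1J_-\,d\xi$ is nonincreasing in $t$. It tends to $0$ as $t\to0$, so $J\ge0$. Since $J(0,t)=0$, we obtain
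\[
t^2\partial_t(u/h)=J_\xi(0,t)\ge0.
\]
By approximation and Lemma \ref{model}(a), (\ref{time}) holds for all positive solutions.

\medskip\noindent{\it Step 3: $(\ref{main})$ in general.} We first show that positive solutions are analytic in time (compare \cite{DZ}). If $u$ is a nonnegative solution, then by (\ref{time}) so is $(\partial_t+\rho^2+c/s)u$ for $t>s$. Use this $j+1$ times with $s=\delta/(j+1)$, moving the origin of time at each step. It follows that the time derivatives of $F=e^{(\rho^2+c/s)t}u$ of order at most $j+1$ are nonnegative for $t>\delta$. Taylor's formula gives $0\le\partial_t^iF(x,t)\le i!\,\delta^{-i}F(x,t+\delta)$ for $i\le j$. Expanding $(\partial_t-c/s)^jF$, we find
\begin{equation}\label{analytic}
|(\partial_t+\rho^2)^ju(x,t)|\le C(m,\delta)^{j+1}j!\,u(x,t+\delta),\qquad\delta<t<T-\delta.
\end{equation}
Each term of (\ref{S}) solves (\ref{heat}). So by (\ref{analytic}) and interior regularity, the series converges in $C^\infty_{loc}$, and its sum depends continuously on $u\ge0$ for locally uniform convergence. Thus (\ref{main}), $Y\ge0$ and $J\ge0$ extend to all positive solutions.

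\medskip\noindent{\it Step 4: the cases of equality.} Since $U\ge u>0$, we may take $v=U$ in Lemma \ref{kato}. Then $G=0$, and
\begin{equation}\label{super}
U(\partial_t-L)U=\mathcal R\ge0.
\end{equation}
Suppose that $U=u$ at $(x_0,t_0)$. By the strong maximum principle, $U=u$ and $\mathcal R=0$ for $t\le t_0$. So $M$ is the model space, and for these times $A=Fu$ and $\nabla B=-u\nabla F$, with $F=\cosh d(o_t,\cdot)$. The first equation in (\ref{system}) reduces to $\partial_tF=0$, so $o_t=o$ is fixed.

If $M$ is the model space and $u=p_t(\cdot,y)$, then $u(y,\cdot)$ is a multiple of $h$. At $x=y$, therefore, $V$ is a multiple of $V^0$, $Z$ is constant, and $A=u$. Since $u\le U\le A$, the previous paragraph applies for every $t_0$. It shows that $U=u$ and $A=u\cosh d(y,\cdot)$ everywhere.

Return to a general $u$ with equality at $(x_0,t_0)$, and let $d\nu_s=p_{t_0}(o,\cdot)u(\cdot,s)\,d\mu$. By (F2), linearity and Step 3, the integral $\int(\cosh d(o,\cdot)-1)\,d\nu_s$ is the value at $(o,t_0)$ of $A-u$ for the shifted solution $u(\cdot,\cdot+s)$. It therefore tends to $0$ with $s$, and $\nu_s\to u(o,t_0)\delta_o$ weakly. For $t<t_0$ the function $p_t(x,\cdot)/p_{t_0}(o,\cdot)$ is bounded, by \cite[Theorem 2.2]{LL}. Integrating it against $\nu_s$ and letting $s\to0$ gives $u(x,t)=Cp_t(x,o)$. By (F2) this holds for all $t$.

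Finally, suppose that $\partial_t(u/h)=0$ at $(x,t_0)$. Then $J_\xi(0,t_0)=0$, and Hopf's lemma gives $J(\cdot,t_0)\equiv0$ on $[0,1]$. Hence $Y_\xi(1,t_0)=0$, and in the same way $Y(\cdot,t_0)\equiv0$. So $A=u$ at $(x,t_0)$, and we are in the equality case of Theorem \ref{exact} with $o=x$. The converse is clear. \eop

\subsection{Proof of Theorem \ref{grad}}

Inequalities (\ref{C}) and (\ref{Clin}) are equivalent because $(w-\rho)_+^2=\sup_{\alpha>1}\big(\frac{w^2}\alpha-\frac{\rho^2}{\alpha-1}\big)$ for $w\ge0$. By approximation it suffices to treat $u=\varepsilon+P_tu_0$, with $\varepsilon>0$ and $P_tu_0$ elementary. Put
\[
f=\log u,\quad w=|\nabla f|,\quad k=w-\rho,\quad E=f_t+\rho^2+\frac ct,\quad\mathcal L=\partial_t-L-2\nabla f\cdot\nabla.
\]
By (F1), on bounded time intervals all $\partial_t^ju$ and $\nabla\partial_t^ju$ are bounded, and $w,f_t\to0$ at infinity. Applying (\ref{time}) to $P_tu_0$ gives $E>0$. Moreover
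\[
\mathcal Lf_t=0,\qquad\mathcal Lw^2=-2|\nabla^2f|^2-2Ric(L)(\nabla f,\nabla f).
\]
In particular $\mathcal Lw^2\le-\frac2m(w^2-f_t)^2+2Kw^2$, whence $\mathcal L(t^2w^2)\le2t(1+Kt)f_t+\frac m2(1+Kt)^2$. The maximum principle gives the Bakry-Qian inequality (\ref{BQ}) with $m$ in place of $n$. In our notation it reads
\begin{equation}\label{BQ2}
w^2\le\Big(1+\frac{4\rho t}3\Big)\Big(E-\frac{(1-\rho)_+}t\Big)-\rho^2+\frac{m\rho}3+\frac{2\rho^2t}3.
\end{equation}

At a first point where (\ref{C}) fails, we shall see that $f_{tt}$ must be very negative. We therefore begin with two lower bounds for $f_{tt}$. The first comes from Theorem \ref{exact} and serves for small $k$.

\begin{lemma}\label{ftt1}
Let $\Lambda(z)=(z^2+\frac52)\big(5+\sqrt{10z^2+\frac{125}4}\big)$. Then
\[
-t^2f_{tt}\le2tE-c+t^{-2}\Lambda(t\sqrt E).
\]
\end{lemma}
{\it Proof}. For an elementary solution, $B(t)=2\int_0^te^{(1-K)(t-s)}P_{t-s}A(s)\,ds\ge0$ by (\ref{system}) and (\ref{main}). The constant $\varepsilon$ also gives $B\ge0$. Fix $x$, put $\tau=-1/t$, and consider the Appell transform
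\[
D(\xi,\tau)=t^{1/2}e^{t\xi^2/4+\rho^2t}S(x,t\xi,t),\qquad0\le\xi\le2.
\]
Then $D_\tau=D_{\xi\xi}$, $D(0,\tau)=0$, $D(2,\tau)\ge0$, and $D\to0$ uniformly as $\tau\to-\infty$. By the Poisson formula for the strip, the function $\gamma(\tau)=D_\xi(0,\tau)=t^{3/2}e^{\rho^2t}u(x,t)$ equals $\Theta*D(2,\cdot)$, where $\Theta$ is supported in $[0,\infty)$ and has Laplace transform
\[
\frac{\sqrt\sigma}{\sinh2\sqrt\sigma}=\frac12\prod_{j\ge1}\frac{\lambda_j}{\sigma+\lambda_j},\qquad\lambda_j=\frac{\pi^2j^2}4.
\]
Let $l\ge1$ be an integer and $d=\frac52(l+2)$. For $j\le l+1$ we have $\lambda_j\le\lambda_j':=\frac52+(j-1)d$, so $(\sigma+\lambda_j')/(\sigma+\lambda_j)$ is the Laplace transform of a finite positive measure. Also $\prod_{j\le l+1}(\sigma+\lambda_j')^{-1}$ is, up to a positive factor, the transform of $e^{-5s/2}\vartheta(s)$, where $\vartheta(s)=(1-e^{-ds})^l$. Hence $\hat\gamma=e^{5\tau/2}\gamma$ has the form $\vartheta*F$ with $F\ge0$ continuous and $O(e^{5\tau/2})$ at $-\infty$.

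Now $\vartheta(0)=0$, $\vartheta'\ge0$ and $\vartheta''+d\vartheta'=\frac{l-1}l\vartheta'^2/\vartheta$. The Cauchy-Schwarz inequality gives $\hat\gamma''+d\hat\gamma'\ge\frac{l-1}l\hat\gamma'^2/\hat\gamma$. So $\nu=\hat\gamma'/\hat\gamma$ satisfies
\[
\nu\ge0,\qquad-\nu'\le\nu\Big(5+\frac{5l}2+\frac\nu l\Big).
\]
At a given time choose $l$ with $l(l-1)\le2\nu/5\le l(l+1)$. Then $|\frac{5l}2-\frac\nu l|\le\frac52$, and so $-\nu'\le\nu(5+\sqrt{10\nu+25/4})$. Finally,
\[
\nu-\tfrac52=t^2E-(c-\tfrac32)t,\qquad-t^2f_{tt}=-t^{-2}\nu'+2tE-2c+\tfrac32,
\]
and the lemma follows from $c\ge\frac32$. \eop

The second bound serves for large $k$. Its proof follows the Brownian bridge, in the spirit of thermodynamic uncertainty relations \cite{BS} and of the study of the entropic cost in \cite{CT}.

\begin{lemma}\label{ftt2}
Fix $t>0$. Suppose that, for some constants $\alpha>0$ and $b$, every positive solution $v$ satisfies $|\nabla\log v|^2\le\alpha(\partial_s\log v+c/s)+b$ at all times $s<t$. Then, at time $t$,
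\[
-f_{tt}\le\frac6{5t}\Big((\alpha+1)f_t+\frac{5\alpha c}{2t}+b\Big).
\]
\end{lemma}
{\it Proof}. Fix $x$ and let $y=f_t(x,t)$. For $0<s<t$ put $v=p_{t-s}(x,\cdot)$, and consider the probability measure $d\pi_s=u(\cdot,s)v\,d\mu/u(x,t)$. Let
\[
I(s)=\int f_{ss}\,d\pi_s,\qquad\Sigma(s)=\int|\nabla f-\nabla\log v|^2\,d\pi_s.
\]
We have $\int uLv\,d\mu=\int vLu\,d\mu=-\int\langle\nabla u,\nabla v\rangle\,d\mu=u_t(x,t)$; differentiation under the integral is justified by (\ref{analytic}) and (\ref{time}). Applying the hypothesis to $u$ and to the heat kernel gives
\begin{equation}\label{Sigma}
0\le\Sigma(s)\le2(\alpha+1)y+\alpha c\Big(\frac1s+\frac1{t-s}\Big)+2b.
\end{equation}
The function $uf_{ss}=u_{ss}-u_s^2/u$ is bounded, and so is $(\partial_s-L)(uf_{ss})=2u|\nabla f_s|^2$. By Duhamel's formula, $I'=2\int|\nabla f_s|^2d\pi_s$, and $I(s)\to f_{tt}(x,t)$ as $s\to t$. On the other hand $f_{ss}=Lf_s+2\langle\nabla f,\nabla f_s\rangle$. Since $v$, $\nabla v$, $\nabla f_s$ and $f_{ss}$ are in $L^2(\mu)$, we may integrate by parts to get
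\[
I=\int\langle\nabla f_s,\nabla f-\nabla\log v\rangle\,d\pi_s,\qquad\text{so that}\qquad I^2\le\tfrac12I'\Sigma.
\]
If $f_{tt}(x,t)<0$, then $I<0$ on $(0,t)$ and $(-1/I)'\ge2/\Sigma$. With $\chi(s)=6s(t-s)/t^3$, which has integral one, it follows that
\[
-f_{tt}(x,t)\le\Big(\int_0^t\frac{2\,ds}\Sigma\Big)^{-1}\le\frac12\int_0^t\chi^2\Sigma\,ds.
\]
The resulting bound is trivial if $f_{tt}(x,t)\ge0$. Insert (\ref{Sigma}), and use $\int\chi^2=6/(5t)$ and $\int\chi^2/s=\int\chi^2/(t-s)=3/t^2$. \eop

We now prove (\ref{C}) by induction on the time interval. Suppose that it holds for all positive solutions at all times up to $T_1\ge0$. We show that it holds up to $T_2$, where $T_2=\frac{11}{10}T_1$ if $T_1>0$, and $T_2>0$ is a small constant depending on $m$ if $T_1=0$. Define
\[
\Psi(k,t)=\begin{cases}\dfrac{2k}{3t}+\dfrac{k^2}2&\text{if }t\ge1\text{ and }0\le kt\le\frac43,\\[1ex]k_+^2&\text{otherwise.}\end{cases}
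\]
Then $\Psi\ge k_+^2$. For $t\ge1$ and $k\ge0$, $\Psi$ is the larger of the two expressions. We claim that $E>\Psi$ on $M\times(0,T_2]$.

Suppose not. The function $\Psi$ is upper semicontinuous, $E>0$, $E\to\infty$ uniformly as $t\to0$, and $k<0$ near infinity. So the set where $E\le\Psi$ is compact. Take a point of it with $t$ minimal, and put $z=kt$ at this point. Then $k>0$.

\medskip\noindent{\it Case 1: $t\le1$ and $z\le\frac43$.} From (\ref{BQ2}),
\begin{align*}
E-k^2&\ge\frac{(1-\rho)_+}t+\frac\rho{3+4\rho t}\,(6k-4tk^2+2\rho-1)\\
&\ge(1-\rho)_+\cdot\frac12+\min\{\rho,1\}\cdot\frac{1+6k-4tk^2}7.
\end{align*}
Here we used $2\rho-1\ge1-2(1-\rho)_+$ and $\frac{2\rho}{3+4\rho t}\le\frac1{2t}$. The last line is a convex combination of two positive numbers. For $t=1$ both exceed $\frac23k-\frac12k^2$. So $E>\Psi$, a contradiction.

\medskip
In the remaining cases $\Psi$ is continuous near the point. Let $\psi$ be the expression $\frac{2k}{3t}+\frac{k^2}2$ if $z\le\frac43$, and $k^2$ otherwise. Then $G=E-\psi$ vanishes at the point, and there $\nabla G=0$, $G_t\le0$ and $\mathcal LG\le0$. Let $e=\nabla f/w$ and $q=-t\nabla^2f(e,e)$.

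As in the sharp elliptic gradient estimate \cite{LW}, we separate the direction $e$ in the Bochner formula. With $\eta=\nabla^2f(e,e)-Lf$, this gives
\[
-w\mathcal Lw=|\nabla^2f|^2-|\nabla w|^2+Ric(L)(\nabla f,\nabla f)\ge\frac{\eta^2}{m-1}-(m-1)w^2\ge2w(\eta-2\rho w).
\]
Since $Lf=f_t-w^2$ and $E=\psi$, we have $\eta-2\rho w=k^2-\psi+(c-q)/t$. Also $|\nabla w|^2\ge q^2/t^2$. Thus $t^2\mathcal LG\le0$ implies
\begin{equation}\label{touch}
0\ge-c-t^2\psi_t+\psi_{kk}q^2+2t\psi_k\big(c-q+t(k^2-\psi)\big).
\end{equation}

\medskip\noindent{\it Case 2: $t>1$ and $z\le\frac43$.} Here $t\psi_k=\frac23+z$ and $\psi_{kk}=1$. Minimizing (\ref{touch}) over $q$ gives
\[
0\ge\Big(\frac13+2z\Big)c-\Big(\frac23+z\Big)^2+\frac zt\Big(\Big(z-\frac13\Big)^2-\frac13\Big)\ge\frac1{18}+z\Big(\frac43-z\Big),
\]
because $c\ge\frac32$ and $t>1$. This is a contradiction.

\medskip
From now on $z>\frac43$ and $E=\psi=k^2$. Then (\ref{touch}) reads
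\[
2(q-c)^2-4(z-c)(q-c)+c(2c-1)\le0.
\]
The discriminant must be nonnegative, so $|z-c|\ge\sqrt{c^2-c/2}\ge\max\{c-\frac12,\frac45c\}$. As $z>\frac12$, we conclude that
\begin{equation}\label{q}
z\ge\frac95c\ge2.7,\qquad q\ge c+\frac{c(2c-1)}{4(z-c)}.
\end{equation}
From $\nabla G=0$ we get $w_t=\nabla_ef_t=2k\nabla_ew=-2kq/t$. So $G_t\le0$ becomes
\begin{equation}\label{neg}
-t^2f_{tt}\ge4zkq-c.
\end{equation}

\medskip\noindent{\it Case 3: $z>\frac43$ and $k\le\frac56$.} By (\ref{neg}) and Lemma \ref{ftt1}, $(4q-2)z^3\le k\Lambda(z)$. By (\ref{q}) and $c\ge\frac32$,
\[
4q-2\ge4+\frac3{z-3/2}\ge4+\frac{18}{z^2}.
\]
For $z\ge2.7$ we have $\sqrt{10z^2+125/4}\le3.2z+1.6$. Hence $4.8z^3+21.6z\le(z^2+2.5)(3.2z+6.6)$, that is,
\[
1.6z^3-6.6z^2+13.6z-16.5\le0.
\]
This cubic is increasing and exceeds $3$ at $z=2.7$, a contradiction.

\medskip\noindent{\it Case 4: $z>\frac43$ and $k>\frac56$.} First let $T_1=0$. If $T_2\le\min\{1,\frac3{4\rho}\}$, then (\ref{BQ2}), which extends to all positive solutions, gives the hypothesis of Lemma \ref{ftt2} with $\alpha=2$ and $b=b(m)$. With (\ref{neg}) and $q\ge\frac32$ we get $6zk\le3.6zk+C(m)$. Since $zk=z^2/t\ge7/T_2$, this is impossible for small $T_2$.

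Now let $T_1>0$. By the induction hypothesis and translation in time, (\ref{Clin}) holds at each time $s<t$ with $1/s$ replaced by $1/\min\{s,T_1\}\le\frac1s+\frac1{10t}$. So Lemma \ref{ftt2} applies with any $\alpha>1$ and $b=\frac{\alpha c}{10t}+\frac{\rho^2\alpha^2}{\alpha-1}$. Optimizing in $\alpha$ gives
\[
-t^2f_{tt}\le\frac{6t}5\Big(2k^2+\frac{3c}{5t}+2\rho\sqrt{k^2+\frac{8c}{5t}}\Big)\le\frac65\Big(2zk+\frac{3c}5+2\rho z+\frac{8\rho c}{5k}\Big).
\]
Together with (\ref{neg}), this yields
\[
zk(q-0.6)\le0.6\rho z+0.48\rho c/k+0.43c.
\]
Put $\sigma=c-\frac12=\max\{\rho,1\}$ and $\zeta=(z-c)/c>0$. By (\ref{q}), $q-0.6\ge\sigma(0.9+\frac1{2\zeta})$. Dividing by $\sigma c$ and using $k>\frac56$, we obtain
\[
\frac3{20}(1+\zeta)+\frac5{12}\Big(1+\frac1\zeta\Big)\le1.006.
\]
The left side is at least $\frac3{20}+\frac5{12}+\frac12=\frac{16}{15}$. This contradiction proves (\ref{C}).

\medskip
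It remains to check optimality on $\Hy^n$. If (\ref{C}) holds with a constant $c$, then $t^ce^{\rho^2t}h(t)$ is nondecreasing. Since $e^{\rho^2t}h(t)$ is comparable to $t^{-n/2}$ for small $t$ and to $t^{-3/2}$ for large $t$, we need $2c\ge\max\{n,3\}$. In the upper half-space model, $u=e^{s(s-2\rho)t}x_n^s$ is a positive solution. For $s=\alpha\rho/(\alpha-1)$, the left side of (\ref{Clin}) equals $\rho^2\alpha^2/(\alpha-1)$ at all times. \eop

\subsection{Proof of Theorem \ref{harn}}

Join $x$ to $y$ by a minimizing geodesic of constant speed $v=d(x,y)/(t-s)$. By (\ref{C}), the derivative of $f=\log u$ along it at time $\tau$ is at least
\[
f_\tau-vw\ge k_+^2-vk-v\rho-\rho^2-\frac c\tau\ge-\Big(\frac v2+\rho\Big)^2-\frac c\tau.
\]
Integrate over $s\le\tau\le t$. \eop

\begin{remark}\rm
Inequalities (\ref{time})--(\ref{Clin}) and Theorem \ref{harn} remain true for $\phi\in C^2(M)$, the setting of \cite{LL}. Approximate $\phi$ by smooth functions in the Whitney $C^2$ topology, at an arbitrarily small cost in $K$. The elementary solutions converge in $C^{2,1}_{loc}$, by Schauder estimates and the uniqueness of bounded solutions.
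\end{remark}

\section{A $W$-entropy which is constant on hyperbolic space}

By (\ref{super}), the function $U$ is a supersolution of the heat equation. The monotonicity of $W$ is the integrated form of this fact.

\medskip\noindent{\bf Proof of Theorem \ref{W}}. First consider an elementary solution. By finite propagation speed, $S(\cdot,a,0)$ has compact support. Its integral $I(a)$ satisfies $I''=\rho^2I$, $I(0)=0$ and $I'(0)=\int u_0\,d\mu$. Since $P_t$ preserves integrals, $\int A\,d\mu=e^{mt}\int u_0\,d\mu$. The heat kernel is a limit of elementary solutions of mass at most one. So Fatou's lemma and $u\le U\le A$ give $0\le\mathcal E\le e^{mt}-1$.

Let $t_1<t_2$. By (\ref{super}) and (F2), $U(\cdot,t_2)\ge P_{t_2-t_1}U(\cdot,t_1)$. Integration gives $\mathcal E(t_2)\ge\mathcal E(t_1)$, and therefore
\[
W(t_2)-W(t_1)=-\int_{t_1}^{t_2}\frac{d\mathcal E(t)}{2t}\le0.
\]
If equality holds, then $\mathcal E$ is constant on $[t_1,t_2]$, so $U(\cdot,t)=P_{t-t_1}U(\cdot,t_1)$ there. Hence $\mathcal R=0$, and $M$ is the model space by Lemma \ref{kato}. Conversely, on the model space $U=u$ by Theorem \ref{exact}. \eop

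\section{Comparison with hyperbolic space and with earlier estimates}

\subsection{Proof of Theorem \ref{counter}}

Let $k^{(d)}_t(r,s)$ be the heat kernel of the radial Laplacian of $\Hy^d$ with respect to $\sinh^{d-1}s\,ds$. It is smooth and even in $s$. The function $p=k^{(3)}_t(r,0)$ is a multiple of $t^{-3/2}e^{-t-r^2/4t}r/\sinh r$, and
\[
w:=-\partial_r\log p=\frac r{2t}+\ell(r).
\]
Since $w_r>0$, we may use $(t,w)$ as coordinates on $(0,\infty)^2$ and define a smooth function $\Phi$ by $\Phi(t,w)=\partial_t\log p$. Then $w_t+\Phi_ww_r=0$, and (\ref{YZ3}) is equivalent to
\begin{equation}\label{false}
\partial_t\log u\ge\Phi(t,|\nabla\log u|).
\end{equation}

Consider the cone $\mathcal C$ with metric $dr^2+\frac8{15}\sinh^2r\,g_{S^2}$, $r>0$. It is the boundary of a convex circular cone in $\Hy^4$, minus the tip. Rounding the tip gives smooth complete convex hypersurfaces $M_j$ which coincide with $\mathcal C$ for $r\ge1/j$. By the Gauss equation their sectional curvature is at least $-1$. Suppose that (\ref{false}) holds on every $M_j$.

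Let $\theta$ be the polar angle on $S^2$, and let $0\le\eta\in C_0^\infty(0,\infty)$. The bounded solutions on $M_j$ with initial data $\eta(r)(1\pm\cos\theta)$ subconverge locally smoothly to a bounded solution on $\mathcal C$. Such a solution is unique, because $\varphi=\coth r+\cosh r$ is proper on $\mathcal C$ and $\Delta\varphi\le3\varphi$. It can be found by separation of variables, since
\[
\Delta\big(\sinh^{3/2}r\;F(r)\cos\theta\big)=\sinh^{3/2}r\,\Big(F''+5\coth r\,F'+\frac{21}4F\Big)\cos\theta.
\]
Letting $\eta$ concentrate at $r=s$, we see that
\[
u_s^\pm=k^{(3)}_t(r,s)\pm e^{21t/4}(\sinh r\sinh s)^{3/2}k^{(6)}_t(r,s)\cos\theta
\]
satisfies (\ref{false}) wherever it is positive. As $s\to0$ we have, in $C^1_{loc}$,
\[
u_s^\pm=p\,(1\pm s^{3/2}v\cos\theta)+O(s^2),\qquad v=e^{21t/4}\sinh^{3/2}r\;k_t^{(6)}(r,0)/p>0.
\]
At $\theta=0$, inequality (\ref{false}) gives $\pm s^{3/2}(v_t+\Phi_wv_r)+O(s^2)\ge0$. Hence $v_t+\Phi_wv_r=0$, which means that $v=F(w)$ for a smooth function $F$.

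Let $\mathcal L=\partial_t-\partial_r^2-2(\coth r-w)\partial_r$. The heat equations for $p$ and $pv\cos\theta$ give $\mathcal Lw=-2w/\sinh^2r$ and $\mathcal Lv=-\frac{15}4v/\sinh^2r$. Therefore
\[
F''(w)\,(w_r\sinh r)^2=\tfrac{15}4F(w)-2wF'(w).
\]
On each level curve of $w$ we have $r\to0$ as $t\to0$, and $w_r\sinh r=w(1+r^2/6)+O(r^3)$ is not constant. So $F''=0$ and $\frac{15}4F=2wF'$. This forces $F=0$, contradicting $v>0$. \eop

\subsection{The inequalities of Hamilton and of Bakry, Bolley and Gentil}

We drop the normalization $\kappa=1$ and read (\ref{Davies})--(\ref{BBG}) with $m$ in place of $n$.

For $m\ge3$, (\ref{Clin}) improves both terms of (\ref{Davies}). Taking $\alpha=e^{2Kt}$ gives
\[
\frac{|\nabla u|^2}{u^2}-e^{2Kt}\frac{\partial_tu}u\le e^{2Kt}\Big(\frac m{2t}+\frac{(m-1)K}{4(1-e^{-2Kt})}\Big).
\]
This is stronger than (\ref{Ham}) once $Kt\ge\frac18$. As $t\to\infty$ the right side is asymptotic to $\rho^2e^{2Kt}$, and so is the left side at the pole of the model heat kernel.

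For $X\ge0$ the right side of (\ref{BBG}) exceeds $\frac{mK}4(1+\sqrt X)^2$. Hence (\ref{C}) is stronger than (\ref{BBG}) for all values of $\partial_tu/u$ once $Kt\ge4c$. It is also stronger, at any fixed time, for large values of $\partial_tu/u$. For small $Kt$ and moderate gradients, (\ref{BBG}) can be the better of the two. Applied to $u=e^{-\lambda t}v$ with $Lv=-\lambda v$, (\ref{C}) gives, as $t\to\infty$, the sharp elliptic bounds $\lambda\le\rho^2$ and $|\nabla\log v|\le\rho+\sqrt{\rho^2-\lambda}$ (compare \cite{LW}). These do not follow from (\ref{BBG}).

Finally, (\ref{main}) belongs to a family which contains Hamilton's inequality for all $t$ and $m$. For $\theta>0$ and elementary $u$, solve
\[
(\partial_t-L)A=2\theta LB+m\theta^2A,\qquad(\partial_t-L)B=2\theta A+(\theta^2-K)B
\]
by spectral calculus, with initial data $(u_0,0)$. Theorem \ref{exact} is the case $\theta=\kappa$. Rescaling to $\theta=1$ turns this system into (\ref{system}), so Lemma \ref{kato} and Step 1 give $A^2\ge u^2+|\nabla B|^2$ for every $\theta$. As $\theta\to0$, the terms of order $\theta^2$ yield
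\[
\frac{(1-e^{-s})^2}D\,\frac{|\nabla u|^2}{u^2}\le\frac{\partial_tu}u+\frac m{2t}\,\frac{s^2}D,\qquad s=Kt,\quad D=2(s-1+e^{-s}).
\]
This implies (\ref{Ham}), because $s^2e^{-s}\le D\le s^2\le(e^s-1)^2$.

\end{document}
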